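\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{defn}{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\K}{\mathbb K}
\newcommand{\HH}{\mathcal H}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\gp}[3]{\langle #1,#2\rangle_{#3}}

\title{Exponential cellular waists of hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that $n$-generated ideals in the group ring of $G$ are free as soon as $G$ acts on a $\delta$-hyperbolic space with displacement greater than $C\delta\log(n+1)$, where $C$ is an absolute constant. It follows that a continuous map from a closed hyperbolic $d$-manifold to $\mathbb R^m$ has, for each $0<k<d-m$, a fiber on which every cell structure has exponentially many $k$-cells in terms of the injectivity radius. This confirms a conjecture of Gromov and its extension to all $k$ by Avramidi and Delzant, whose bound was sublinear. Both results are optimal up to the value of the constant.
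\end{abstract}
\maketitle

\section{Introduction}
This paper is about how complicated some fiber of a map $M^d\to\mathbb R^m$ must be when $M$ is a closed hyperbolic manifold. Following Avramidi and Delzant \cite{AD2}, we measure a fiber by the least number of $k$-cells in a cell structure on it. For PL maps and $0<k<d-m$ they found a fiber where this number is at least of order $\inj(M)/\log\inj(M)$. They also stated the conjecture, due to Gromov \cite[2.4]{Gr09} for $k=1$, that the true bound is exponential in $\inj(M)$. We prove this conjecture.

The \emph{displacement} of an isometric action of $G$ is the infimum of $d(x,gx)$ over all points $x$ and all $g\ne1$. The algebraic input of \cite{AD2} is the freedom theorem of \cite{AD1}: on a $\delta$-hyperbolic space, displacement greater than $100\delta\log_2((n+1)!)$ forces $n$-generated ideals of the group ring to be free. Our main result lowers this threshold from order $n\log n$ to order $\log n$.

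\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $\K$ be a field, $\delta>0$, and let $G$ act on a geodesic $\delta$-hyperbolic space with displacement greater than $C\delta\log(n+1)$. Then every $n$-generated submodule of a free $\K[G]$-module is free.
\end{theorem}

We also remove the PL hypothesis from the cohomological form of Theorem 2 of \cite{AD2}.

\begin{theorem}\label{families}
Suppose that $n$-generated submodules of free $\K[G]$-modules are free. Let $p:X\to Z$ be a continuous map from a finite cell complex to a metrizable space of covering dimension at most $m$, and let $k>0$. Assume that each fiber of $p$ is an absolute neighborhood retract, homotopy equivalent to a cell complex with at most $n$ $k$-cells. Then for every map $\phi:X\to BG$ and every $\K[G]$-module $V$, the map $\phi^*:H^j(G;V)\to H^j(X;V)$ is zero for $j>k+m$.
\end{theorem}

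Together, these give the exponential waist inequality.

\begin{corollary}\label{waist}
There is an absolute constant $c>0$ such that the following holds. Let $M^d$ be a closed Riemannian manifold of curvature $\le-1$ and let $p:M\to\mathbb R^m$ be continuous. For each $0<k<d-m$ there is a fiber of $p$ on which any cell structure has at least $\frac12e^{c\inj(M)}$ cells of dimension $k$.
\end{corollary}
\begin{proof}
The universal cover is hyperbolic with an absolute constant, and $G=\pi_1M$ acts on it with displacement $2\inj(M)$. So for a suitable $c$, Theorem \ref{main} applies to the largest integer $n\ge0$ with $n+1<e^{c\inj(M)}$. Note that $n+1\ge\frac12e^{c\inj(M)}$. A fiber with a cell structure is a finite complex, hence an absolute neighborhood retract. If all fibers had cell structures with at most $n$ $k$-cells, Theorem \ref{families} would say that the identity of $M=BG$ is zero on $H^d(M;\mathbb F_2)\neq0$.
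\end{proof}

\begin{remark}
Taking $Z$ to be a point, the same proof shows that a Morse function on $M$ has at least $\frac12e^{c\inj(M)}$ critical points of each index $0<k<d$.
\end{remark}

The second corollary is Gromov's conjecture in its group theoretic form. We deduce it in the way \cite{AD1} deduces the version with threshold $n\log n$.

\begin{corollary}\label{groups}
An $n$-generated group acting on a geodesic $\delta$-hyperbolic space with displacement greater than $C\delta\log(n+1)$ is free.
\end{corollary}
\begin{proof}
The augmentation ideal of $\mathbb Q[G]$ is $n$-generated, hence free. By Dunwoody's theorem on groups of cohomological dimension one \cite{Dun}, $G$ acts on a tree with finite stabilizers. These are trivial, because a finite group of isometries of a $\delta$-hyperbolic space has an orbit of diameter $O(\delta)$.
\end{proof}

Gromov asserted this in \cite[5.3.A]{Gr87}. In \cite[2.4]{Gr09} he observed that the argument gives only a threshold of order $n\log n$, and posed the logarithmic one as a conjecture. Weaker thresholds come from \cite{Arz,KW}. The conjectured rate was known along certain sequences of covers of hyperbolic $3$-manifolds \cite{Bel,BD}.

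\subsection*{Strategy of the proof of Theorem \ref{main}}
As in \cite{AD1}, we view module elements as finitely supported functions on the hyperbolic space, and try to shrink the balls that contain the generators. The induction in \cite{AD1} loses about $\log j$ at the $j$-th generator. We use an inductive hypothesis in which these losses do not add up.

\subsubsection*{First step (section \ref{sparse})} We show that a connected piece of an invariant set with polynomially many orbits is equivariantly modeled on a tree, with error $O(\log n)$.

\subsubsection*{Second step (section \ref{local})} We introduce \emph{local} submodules. Their elements can be broken into short pieces without leaving a given convex region at all. Working modulo such a submodule therefore creates no error.

\subsubsection*{Third step (section \ref{bases})} Using the trees, we prove a dichotomy: either all generators can be shrunk at once, or some nonzero functional kills all small elements.

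\subsubsection*{Last step (section \ref{proofmain})} We split off a maximal submodule determined by small elements. It has fewer generators, so it is free and local by induction, and we show that the quotient is free.

\medskip
Theorem \ref{families} is proved in section \ref{continuous}, which is independent of the other sections.

\subsection*{Examples} Section \ref{examples} shows that the logarithm in Theorem \ref{main}, the exponential in Corollary \ref{waist}, and the range of $k$ cannot be improved.

\section{Sparse sets in hyperbolic spaces}\label{sparse}
\subsection{Conventions}
Replace the space by the graph in which two points are adjacent when their distance is at most $\delta$, and attach two infinite rays to every vertex. The resulting graph $\HH$ is hyperbolic with an absolute constant, and its displacement is at least $1/\delta$ times the original one. From now on points are vertices of $\HH$, and the constants in $O(\cdot)$ are absolute.

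We write $B(x,r)$ for closed balls, $N_r(Y)$ for closed neighborhoods, and $\gp xyz=\frac12(d(x,z)+d(y,z)-d(x,y))$. A set $Y$ is \emph{$u$-quasiconvex} if geodesics with ends in $Y$ lie in $N_u(Y)$. In that case $N_v(Y)$ is $q_0$-quasiconvex for all $v\ge u$, where $q_0$ is absolute. \emph{Quasiconvex} means $q_0$-quasiconvex, and we take $q_0$ large enough to include balls and geodesics. A \emph{descent} from $x$ to $Y$ is a shortest path from $x$ to $Y$. Its endpoint is a \emph{foot} of $x$.

We use thinness of polygons and the following standard facts (see \cite[III.H]{BH}; the second part of (H1) is the estimate behind visual metrics).
\begin{itemize}
\item[(H1)] For $k\ge2$ we have $\gp{x_0}{x_k}z\ge\min_i\gp{x_i}{x_{i+1}}z-O(\log k)$. There is an absolute $\kappa>0$ such that
$e^{-2\kappa\gp{x_0}{x_k}z}\le2\sum_ie^{-2\kappa\gp{x_i}{x_{i+1}}z}$.
\item[(H2)] $d(p,z)\le\max\{d(p,x)-d(x,z),\,d(p,y)-d(y,z)\}+2\gp xyz+O(1)$.
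\item[(H3)] Let $z$ be a foot of $x$ on a quasiconvex set $Y$. If $\gp x{x'}z$ exceeds an absolute constant, then $\gp{x'}yz=O(1)$ for all $y\in Y$, and the feet of $x'$ are within $O(1)$ of $z$.
\end{itemize}

It suffices to prove Theorem \ref{main} for $n$ larger than an absolute constant. Fix such an $n$ and put $N=n^5$. Throughout, the displacement exceeds a sufficiently large absolute multiple of $\log N$.

\begin{defn}
A set $S\subset\HH$ is \emph{sparse} if it is a union of at most $N$ orbits. Its \emph{components} are the vertex sets of the components of the subgraph it spans.
\end{defn}
A set whose diameter is less than the displacement contains at most $N$ points of a sparse set.

\subsection{Chains}
In \cite{AD1}, (H1) is applied to chains whose length is exponential in $n$. The next lemma gives a situation where chains have polynomial length.

\begin{lemma}\label{chains}
There is an integer $\theta_0=O(\log N)$ with the following property. Let $\theta\ge\theta_0$ and $D\geq0$ be integers such that the displacement exceeds $5(D+\theta)$. Let $S$ be sparse and $Y$ quasiconvex. Suppose that $c_0,\dots,c_k\in S$, with $k\ge1$, have descents to $Y$ lying in $N_D(S)$, and let $z$ be a foot of $c_0$. If $\gp{c_i}{c_{i+1}}z\ge\theta$ for all $i$, then $\gp{c_0}{c_k}z\ge\theta/2$.
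\end{lemma}
\begin{proof}
Pass to a shortest subchain with the same ends and the same property. By (H1) we can choose $\theta_0$ so that $\gp{c_0}{c_i}z\ge\theta/2$ for $i\le2N$. It remains to rule out $k>2N$.

For $i\le2N$, the descent of $c_i$ ends within $O(1)$ of $z$ by (H3). If its length is at most $D+2\theta$, put $s_i=c_i$. Otherwise let $s_i\in S$ be within $D$ of its point at distance $D+2\theta$ from $Y$, so that $\gp{s_i}{c_i}z\ge2\theta$. All the $s_i$ lie in $B(z,2D+2\theta+O(1))$, so two of $s_0,s_2,\dots,s_{2N}$ coincide, say $s_i=s_j$. Then $c_i=c_j$ or $\gp{c_i}{c_j}z\ge2\theta-O(1)\geq\theta$. In either case the chain can be shortened.
\end{proof}

\begin{lemma}\label{qc}
Components of sparse sets are $\lambda$-quasiconvex, where $\lambda=\theta_0+1$.
\end{lemma}
\begin{proof}
Let $\Omega$ be a finite path in a component, starting at $x$. We claim that all geodesics from points of $\Omega$ to $x$ lie in $N_\lambda(\Omega)$. If not, choose $c_0\in\Omega$ and $z\notin N_\lambda(\Omega)$ on a geodesic $[c_0,x]$, with $h=d(x,z)$ maximal. Then $z$ is a foot of $c_0$ on $Y=B(x,h)$, and all descents from $\Omega$ to $Y$ lie in $N_{\lambda+1}(\Omega)$. Consecutive points of $\Omega$ have product at least $\theta_0$ at $z$. So Lemma \ref{chains} gives $\gp{c_0}xz\ge\theta_0/2$, whereas this product is zero.
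\end{proof}

\subsection{A tree model for a sparse set}
Equivariant trees are commonly built from nested cuts or tracks \cite{Dun,MSW}. What we need in addition is a logarithmic bound on the error. We get it by allowing a cut to be wide only when both of its sides are heavy.

\begin{proposition}\label{trees}
Let $S$ be sparse. There is a forest, with one tree $T_\alpha$ for each component $\alpha$ of $S$, a free action of $G$ on it, and an equivariant choice of points $x_t\in\alpha$ for the vertices $t\in T_\alpha$, such that:
\begin{itemize}
\item[(T1)] each point of $\alpha$ is within $O(\log N)$ of some $x_t$ with $t\in T_\alpha$, and $d(x_t,x_{t'})=O(\log N)$ for adjacent $t,t'$;
\item[(T2)] if $t$ lies on the path from $t'$ to $t''$, then $\gp{x_{t'}}{x_{t''}}{x_t}=O(\log N)$.
\end{itemize}
\end{proposition}
\begin{proof}
One-point components are trivial, so consider a larger component $\alpha$. Put $\ell=2\lambda+1$ and call a pair of points of $\alpha$ at distance at most $\ell$ a \emph{link}. By Lemma \ref{qc}, any two points of $\alpha$ are joined by a path of links whose vertices are within $\lambda$ of a geodesic between them.

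\emph{Mass.} Let $a\le\kappa$ be the reciprocal of a large absolute integer, chosen below. For $L\subset\alpha$ and $x\in\HH$ set
$$m(L,x)=\sum_{c\in L}e^{-a\,d(x,c)}.$$
We claim that $m(\alpha,x)\le2N$. Take an integer $R=O(\log N)$ with $R\ge2\lambda$ and $e^{aR/2}\ge2N$, and let $y$ be a foot of $x$ on $\alpha$. By Lemma \ref{qc}, each point of $\alpha\cap B(y,jR)$ is within $2R$ of $\alpha\cap B(y,(j-1)R)$. So the first set has at most $N^j$ points. Since $d(x,c)\ge d(y,c)/2$ for $c\in\alpha$, we get $m(\alpha,x)\le\sum_{j\ge1}N^je^{-a(j-1)R/2}\le2N$.

\emph{Cuts.} A \emph{cut} is a partition of $\alpha$ into nonempty sides $L,L'$ for which there are a center $x\in\HH$ and a real radius $\varrho$ such that all links from $L$ to $L'$ lie in $B(x,\varrho)$ and
\begin{equation}\label{heavy}
e^{\kappa(\varrho-\ell)}\le\min\{m(L,x),m(L',x)\}.
\end{equation}
Then $\varrho=O(\log N)$, and
\begin{equation}\label{opposite}
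\gp c{c'}x\le\varrho+\lambda\qquad(c\in L,\ c'\in L').
\end{equation}
A cut is determined by the links that cross it. So each link crosses finitely many cuts, and two points are separated by finitely many cuts.

Two cuts are \emph{nested} if a side of one misses a side of the other. A cut is nested with its translates by $g\neq1$ stabilizing $\alpha$. Indeed, by \eqref{opposite} the points $c$ with $\gp c{gx}x>\varrho+\lambda+O(1)$ lie in one side of the cut, and those with $\gp cx{gx}>\varrho+\lambda+O(1)$ lie in one side of its translate. Every $c$ is of one of these kinds, because the two products add up to $d(x,gx)$.

Choose a maximal $G$-invariant family of cuts of the components of $S$, pairwise nested in each component. Since two points are separated by finitely many of them, the chosen cuts of $\alpha$ are the edges of a tree $T_\alpha$, and there is an equivariant map $\pi$ from $\alpha$ to its vertices such that each edge induces its own cut \cite[Theorem 2.1]{Dun}. A vertex $t$ partitions $\alpha$ into \emph{blocks}: the far sides of the edges at $t$, and the single points of $\pi^{-1}(t)$. Every block $O$ has a center $x_O$ and a radius $\varrho_O=O(\log N)$ such that the links leaving $O$ lie in $B(x_O,\varrho_O)$ and $e^{\kappa(\varrho_O-\ell)}\le m(O,x_O)$. For a single point, take the point itself and radius $\ell$.

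\emph{Claim: the centers of the blocks at $t$ form a set of diameter $O(\log N)$.}
Let $\gamma$ be a geodesic between two centers, identified with an interval of integers. Choose a foot $\tau_O\in\gamma$ of each $x_O$, and put
$$w_O=m(O,x_O)e^{-a\,d(x_O,\gamma)},\qquad\psi(z)=\sum_Ow_Oe^{-\kappa|z-\tau_O|}\quad(z\in\gamma).$$
The triangle inequality gives
\begin{equation}\label{mass}
w_Oe^{-a|z-\tau_O|}\le m(O,z),
\end{equation}
and hence $\psi\le2N$. The constants $b,C_1,\dots,C_4$ below are absolute and independent of $a$. Choose $b$ and $C_1$ so that $\gp{x_O}{x_{O'}}z\le C_1$ whenever $\tau_O\le z-b$ and $\tau_{O'}\ge z+b$.

Let $z$ be at distance at least $b$ from the ends of $\gamma$, and define $\varrho$ by $e^{\kappa(\varrho-\ell)}=C_2\psi(z)$. Join two blocks if some link between them has an end $p\notin B(z,\varrho)$. Since $d(z,x_O)\ge d(x_O,\gamma)+|z-\tau_O|-O(1)$, each of the two blocks $O$ then satisfies
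$$e^{-2\kappa\gp{x_O}pz}\le e^{-\kappa(\varrho+d(z,x_O)-\varrho_O)}\le\frac{C_3\,w_Oe^{-\kappa|z-\tau_O|}}{C_2\,\psi(z)}.$$
By (H1), the ends $O,O'$ of a chain of distinct joined blocks satisfy $e^{-2\kappa\gp{x_O}{x_{O'}}z}\le4C_3/C_2$. Take $C_2>4C_3e^{2\kappa C_1}$. Then no chain goes from a block with $\tau_O\le z-b$ to one with $\tau_O\ge z+b$. So $\alpha$ splits into nonempty unions of blocks $L_-$ and $L_+$, where $L_\pm$ contains all blocks with $\pm(\tau_O-z)\ge b$, and all links from $L_-$ to $L_+$ lie in $B(z,\varrho)$. Such a link exists, so $\varrho\ge0$. That is, $\psi(z)\ge e^{-\kappa\ell}/C_2$.

Let $z_0$ be a midpoint of $\gamma$. Among the points $z$ just considered, choose one that minimizes $\psi(z)e^{a|z-z_0|}$. The two bounds on $\psi$ give $|z-z_0|=O(\log N)$. So if the length of $\gamma$ is a large multiple of $\log N$, then $z$ is far from both ends, and $\psi(z\pm i)\ge\psi(z)/e$ for $1\le i\le1/a$. Therefore
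$$\frac{\psi(z)}{ea}\le\sum_{i=1}^{1/a}\psi(z\pm i)\le C_4\big(\psi(z)+m(L_\pm,z)\big).$$
For the second inequality, note that a block with $\pm(\tau_O-z)<b$ contributes $O(w_Oe^{-\kappa|z-\tau_O|})$, that any other block contributes $O(w_Oe^{-a|z-\tau_O|})$, and use \eqref{mass}. Now fix $a$ with $1/(eaC_4)\ge C_2+1$. Then $m(L_\pm,z)\ge C_2\psi(z)$, which is \eqref{heavy}. So $\{L_-,L_+\}$ is a cut.

Every cut in our family has a side contained in a block at $t$, so it is nested with the new cut. Neither $L_-$ nor $L_+$ is a single block: each contains the block centered at an end of $\gamma$, and the links leaving that block are far from $z$. So the new cut is not in the family. Adding its orbit contradicts maximality, and the claim follows.

Let $\beta_t$ be the set of ends of links between different blocks at $t$. By the claim, it is a nonempty finite set of diameter $O(\log N)$. Its stabilizer is therefore trivial, and we may choose $x_t\in\beta_t$ equivariantly. Property (T1) holds because $c\in\beta_{\pi(c)}$ and because adjacent vertices have intersecting sets $\beta_t$. In particular no edge is inverted. For (T2), take an edge at $t$ on the path from $t'$ to $t''$. Its cut separates a point of $\beta_{t'}$ from a point of $\beta_{t''}$, so \eqref{opposite} applies.
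\end{proof}

\subsection*{Notation}
Fix a multiple $\sigma$ of $4$, with $\sigma=O(\log n)$, that is at least $10\theta_0$ and at least the bounds in (T1) and (T2). As $n$ is large, every $O(1)$ term below is less than $\sigma/100$. From now on \emph{the displacement is greater than $10^4\sigma$}. This determines the constant $C$ in Theorem \ref{main}.

\section{Local submodules}\label{local}
Let $F$ be the $\K[G]$-module of finitely supported functions from $\HH$ to a fixed $\K$-vector space. For a submodule $A\subset F$ and a set $Z\subset\HH$, let $A(Z)$ be the space of elements of $A$ supported in $Z$. The \emph{radius} and \emph{diameter} of an element are those of its support. A \emph{lift} of a class in $F/A$ is a representative in $F$.

\begin{defn}
Let $\rho\geq0$. A submodule $A\subset F$ is \emph{$\rho$-local} if, for every $\sigma$-quasiconvex set $Y$ and every $t\ge\rho$, the vector space $A(N_t(Y))$ is spanned by its elements of diameter at most $2\rho$.
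\end{defn}
A $\rho$-local submodule is $\rho'$-local for all $\rho'\ge\rho$. The next lemma shows that, modulo a local submodule, the terms of a sum lying in one direction can be separated from the rest.

\begin{lemma}\label{cone}
Let $A$ be $\rho$-local, $Y$ quasiconvex, $S$ sparse, $r\ge\rho$ and $t\ge\rho+\sigma$. For $v$ in a finite set $\Omega$, let $c_v\in S$, let $f_v\in F(B(c_v,r))$, and let $\gamma_v\subset N_{500\sigma}(S)$ be a descent from $c_v$ to $Y$. Fix $u\in\Omega$ and let $z$ be the endpoint of $\gamma_u$. Suppose that
$$\sum_{v\in\Omega}f_v\in A+F(N_t(Y))\qquad\text{and}\qquad d(z,c_v)\ge r-t+\sigma\ \text{ for all }v.$$
Then there is $L\subset\Omega$ containing $u$ such that $\gamma_v$ ends within $\sigma$ of $z$ for all $v\in L$, and
$$\sum_{v\in L}f_v\in A+F\big(N_t(Y)\cap B(z,t+\sigma)\big).$$
\end{lemma}
\begin{proof}
If $d(z,c_u)<\sigma/4$, then $B(c_u,r)\subset B(z,t)$ and we take $L=\{u\}$. Otherwise, let $L$ consist of the indices that can be reached from $u$ by steps $v,w$ with $\gp{c_v}{c_w}z\ge\sigma/4$. Lemma \ref{chains} gives $\gp{c_v}{c_u}z\ge\sigma/8$ for $v\in L$. So these $\gamma_v$ end near $z$ by (H3).

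Put $E_v=(B(c_v,r)\cup N_\rho(\gamma_v))\setminus N_t(Y)$. We first check that
\begin{equation}\label{direction}
\gp p{c_v}z\ge\sigma/2\qquad(v\in\Omega,\ p\in E_v).
\end{equation}
We have $d(p,z)>t$. If $p\in B(c_v,r)$, then \eqref{direction} follows from the hypothesis on $d(z,c_v)$. If $p$ is within $\rho$ of $y\in\gamma_v$, then $d(y,Y)>t-\rho\ge\sigma$. So $\gp pyz$ and $\gp y{c_v}z$ are both at least $\sigma$, and (H1) applies.

If $p\in E_v$ and $p'\in E_w$ are within $2\rho$ of each other, then $\gp p{p'}z\ge t-\rho\geq\sigma$. By \eqref{direction}, this gives $\gp{c_v}{c_w}z\ge\sigma/4$. Hence $E=\bigcup_{v\in L}E_v$ is at distance greater than $2\rho$ from every $E_w$ with $w\notin L$.

Write $\sum_\Omega f_v=a+f$ with $a\in A$ and $f\in F(N_t(Y))$. Then $a$ is supported in $N_t(Y)\cup\bigcup_\Omega E_v$. This set is the $\rho$-neighborhood of the $O(1)$-quasiconvex set
$$N_{t-\rho}(Y)\cup\bigcup_{v\in\Omega}\big(\gamma_v\cup B(c_v,r-\rho)\big).$$
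So $a$ is a sum of elements of $A$ of diameter at most $2\rho$ supported there. Let $a_L$ be the sum of those whose support meets $E$, and set $g=\sum_Lf_v-a_L$. Outside $N_t(Y)$, the terms of $g$ are supported in $E$. All other terms of the identity $\sum_\Omega f_v-a-f=0$ vanish on $E$. Therefore $g\in F(N_t(Y))$.

Finally, let $x$ be in the support of $g$. It is within $r$ of a point $p=c_v$ with $v\in L$, or within $2\rho$ of a point $p\in E$. In both cases $d(x,p)-d(p,z)\le t$ and $\gp p{c_u}z\ge\sigma/8-O(1)$. Choose $y\in Y$ with $d(x,y)\le t$. Then $\gp pyz=O(1)$ by (H3), and (H2) gives $d(x,z)\le t+O(1)$.
\end{proof}

\section{Shrinking a basis}\label{bases}
\subsection{Graded modules}
Let $S$ be sparse. A $\K[G]$-module $Q$ is \emph{graded} if it is a direct sum of subspaces $Q_\alpha$, indexed by the components of $S$, with $gQ_\alpha=Q_{g\alpha}$. It is \emph{graded free} if it has a homogeneous basis. A grading for $S$ induces one for any larger sparse set. A \emph{functional} is a module map to $\K[G]$. The rank of a free module is well defined, as one sees by augmentation.

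A graded module is a direct sum of modules induced from stabilizers of components. These stabilizers are free groups by Proposition \ref{trees}. We use Cohn's theorem that, for a free group $H$, submodules of free $\K[H]$-modules are free \cite[Corollary 7.11.8]{Cohn}. It implies that the kernel of a graded surjection between graded free modules of finite rank is graded free, with rank the difference of the two ranks.

\begin{lemma}\label{split}
A finitely generated graded module is a direct sum $B\oplus Q'$ of graded modules, where $Q'$ is graded free and $B$ has no nonzero functional.
\end{lemma}
\begin{proof}
Consider a finitely generated $\K[H]$-module, where $H$ is the stabilizer of a component. A nonzero map to $\K[H]$ has free image, so it splits off a free summand. Repeat this. The process stops, because the total rank split off is at most the number of generators. The remaining summand has no nonzero map to $\K[H]$, hence none to the free $\K[H]$-module $\K[G]$. Now induce to $G$.
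\end{proof}

\subsection{A dichotomy}
For the rest of this section we are given:
\begin{itemize}
\item an integer $r\ge100\sigma$ and an $(r-24\sigma)$-local submodule $A\subset F$;
\item a union $S$ of at most $N-n^3$ orbits, a graded free module $Q$, and a module map $\phi:Q\to F/A$;
\item generators $e_v$ of $Q$ and points $c_v\in S$, indexed equivariantly by a free $G$-set with at most $n$ orbits, such that $e_v\in Q_\alpha$ when $c_v\in\alpha$, and $\phi(e_v)$ has a lift in $F(B(c_v,r))$.
\end{itemize}
By a lift of $q\in Q$ we mean a lift of $\phi(q)$. We call $q$ \emph{$s$-small} if it lies in some $Q_\alpha$ and has a lift in $F(B(z,s))$ for a point $z$ with $d(z,\alpha)\le200\sigma$.

\begin{proposition}\label{dichotomy}
Either some nonzero functional on $Q$ kills all $(r-14\sigma)$-small elements, or $Q$ has a basis whose elements have lifts of radius less than $r$.
\end{proposition}

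Put $s=r-14\sigma$ and assume that the first alternative fails. We start by choosing at most $n$ $s$-small elements that no nonzero functional kills simultaneously. If $Q\ne0$, pick a nonzero $s$-small element, divide by it, and pass to the free summand given by Lemma \ref{split}. This is a graded free quotient of smaller rank, through which every functional killing the element factors. If the quotient is nonzero, then some $s$-small element survives in it, and we repeat.

For each chosen element, add to $S$ the orbit of a descent from $z$ to $\alpha$. The set $S$ is still sparse, and now $z\in\alpha$ for these elements.

Take the forest given by Proposition \ref{trees} for this $S$. For $p\in N_s(\alpha)$, let $T_p\subset T_\alpha$ be the subtree spanned by the vertices $t$ with $d(p,x_t)\le s+10\sigma$. For $t\in T_\alpha$ put
$$U_t=\{p\in N_s(\alpha):t\in T_p\},\qquad V_t=\{q\in Q_\alpha:q\text{ has a lift in }F(U_t)\}.$$
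By (T1), each chosen element lies in some $V_t$. By (T2) and (H2),
\begin{equation}\label{size}
U_t\subset B(x_t,s+13\sigma)=B(x_t,r-\sigma).
\end{equation}
For $c_v\in\alpha$, fix a vertex $t_v\in T_\alpha$ with $d(c_v,x_{t_v})\le\sigma$.

\begin{lemma}\label{edge}
Let $\{t_1,t_2\}$ be an edge of $T_\alpha$, dividing it into subtrees $T_1\ni t_1$ and $T_2\ni t_2$. Suppose that, for both $i=1$ and $i=2$, the element $q$ lies in the span of the $V_t$ with $t\in T_i$ and the $e_v$ with $t_v\in T_i$ and $d(c_v,x_{t_1})\ge34\sigma$. Then $q\in V_{t_1}\cap V_{t_2}$.
\end{lemma}
\begin{proof}
Put $x=x_{t_1}$ and $U=U_{t_1}\cap U_{t_2}$, so that $B(x,s)\subset U$. Let $Z_i$ be the union of $\{p\in N_s(\alpha):T_p\subset T_i\}$ and the sets $B(c_v,r)\setminus U$, for the $e_v$ allowed on side $i$. Then $q$ has lifts $f_i\in F(U\cup Z_i)$ for $i=1,2$.

Each $p\in Z_i$ satisfies $d(p,x)>s$, and we claim that $\gp p{x_t}x\ge8\sigma$ for some $t\in T_i$. If $T_p\subset T_i$, then $d(p,x)>s+9\sigma$ while $d(p,x_t)\le s+\sigma$ for some $t\in T_p$, and the claim follows. If $p\in B(c_v,r)$, then $\gp p{c_v}x\ge\frac12(s+34\sigma-r)=10\sigma$, and we take $t=t_v$. Now (T2) and (H1) give $\gp{p_1}{p_2}x\le\sigma+O(1)$ for $p_i\in Z_i$. Hence
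$$d(Z_1,Z_2)\ge2s-3\sigma>2(r-24\sigma).$$

The set $U\cup Z_1\cup Z_2$ is the $s$-neighborhood of $\alpha\cup\bigcup B(c_v,14\sigma)$, which is $\sigma$-quasiconvex by Lemma \ref{qc}. As $A$ is $(r-24\sigma)$-local, we can write $f_1-f_2=a_1+a_2$ with $a_i\in A(U\cup Z_i)$. The lift $f_1-a_1=f_2+a_2$ is supported in $U$.
\end{proof}

\begin{lemma}\label{span}
The subspaces $V_t$ span $Q$.
\end{lemma}
\begin{proof}
Their span $Q^\circ$ is a graded submodule containing the chosen elements. Fix a generator $e_v\in Q_\alpha$, and call $e_w$ \emph{far} if $c_w\in\alpha$ and $d(c_v,c_w)>100\sigma$.

Suppose that $e_v$ is not in the span of $Q^\circ_\alpha$ and the far generators. Then some $\K$-linear form $\mu$ on $Q$ has $\mu(e_v)=1$ and vanishes on that span and on all $Q_\beta$ with $\beta\ne\alpha$. It vanishes on all but finitely many $e_w$. So $q\mapsto\sum_g\mu(g^{-1}q)g$ is a nonzero functional killing $Q^\circ$, which is impossible.

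Thus $e_v$ is a finite sum of terms $q_t\in V_t$, with $t\in T_\alpha$, and multiples of far generators. Regard these terms as located at $t$ and $t_w$, respectively. Let $T'$ be the component of $t_v$ in the subgraph spanned by the vertices with $d(x_t,c_v)\le50\sigma$. No far generator is located in $T'$. For an edge leaving $T'$, the sum of the terms beyond it equals $e_v$ minus the remaining terms. The points $x_t$ at the ends of the edge are at least $49\sigma$ from $c_v$ and from all far $c_w$. So this sum lies in $Q^\circ$ by Lemma \ref{edge}. The terms located in $T'$ also lie in $Q^\circ$, and hence so does $e_v$.
\end{proof}

The last step is a linear version of undoing Stallings folds \cite{Sta}.

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Orient the forest invariantly. A \emph{presentation} is an invariant family of finite dimensional subspaces $W_t\subset V_t$, for vertices $t$, and $W_\epsilon\subset W_t\cap W_{t'}$, for edges $\epsilon=\{t,t'\}$. We require that they vanish outside finitely many orbits and that
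$$\bigoplus_\epsilon W_\epsilon\xrightarrow{\ \partial\ }\bigoplus_tW_t\longrightarrow Q\longrightarrow0$$
be exact, where $\partial$ is the difference of the two inclusions.

A presentation exists. By Lemma \ref{span}, we can choose the $W_t$ so that the second map is onto. Since $Q$ is free, its kernel is generated by finitely many relations $\sum q_t=0$, each within one tree. For each of them, root the tree and let $q_\epsilon$ be the sum of the $q_t$ beyond the edge $\epsilon$. By Lemma \ref{edge}, we may add $q_\epsilon$ to $W_\epsilon$ and to the spaces at both ends of $\epsilon$, and we do so equivariantly. In the cokernel of $\partial$, induction from the leaves identifies $q_\epsilon$ with the sum of the old elements beyond $\epsilon$. At the root it yields the given relation. So the cokernel is $Q$.

Choose a presentation that minimizes the sum of $\dim W_\epsilon$ over edge orbits. Suppose that, for some edge $\epsilon$ and endpoint $t$, the space $W_\epsilon$ is not contained in the sum of the other edge spaces at $t$. Take a hyperplane $H\subset W_t$ that contains this sum but not $W_\epsilon$. Replace $W_t$ by $H$ and $W_\epsilon$ by $W_\epsilon\cap H$, equivariantly. This is consistent because the action is free and adjacent vertices lie in different orbits, by (T1). We obtain a subcomplex with acyclic quotient, hence a smaller presentation, which is a contradiction.

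So at each vertex, every edge space lies in the sum of the others. By iterating, each $q\in W_\epsilon$ is a sum of elements of edge spaces arbitrarily far from $\epsilon$ in the tree. For any functional, the coefficient of $1\in G$ vanishes on all but finitely many edge spaces, so it vanishes on $q$. As $Q$ is free, $q=0$. Therefore $Q=\bigoplus_tW_t$. Bases of the $W_t$, for one $t$ in each orbit, form a basis of $Q$, and \eqref{size} bounds the radii of their lifts.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}
Choose points $p,p'$ at depth $1000\sigma$ on the two rays attached to some vertex. A free module with basis $(b_i)$ embeds in $F$, with values in $\bigoplus_i\K b_i$, by sending $b_i$ to the function equal to $b_i$ at $p$ and $p'$ and to zero elsewhere. Every nonzero element of the image $F_0$ has radius at least $1000\sigma$. We work with submodules of $F_0$, so all the radii that occur below are positive.

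For a nonzero finitely generated $J\subset F_0$, let $\nu(J)$ be its minimal number of generators. Let $r(J)$ be the least integer $r$ such that $J$ has $\nu(J)$ generators of radius at most $r$. We say that a submodule is \emph{$s$-tight} if no nonzero functional on it kills all of its elements of radius at most $s$.

Theorem \ref{main} is part (a) of the following statement, whose other parts carry the induction.

\begin{proposition}\label{induction}
Let $0\ne J\subset F_0$ have $\nu(J)\le n$, and put $r=r(J)$. Choose $\nu(J)$ generators of radius at most $r$. Denote their translates by $\xi_v$, and choose centers $c_v$ equivariantly with $\xi_v\in F(B(c_v,r))$. Then:
\begin{itemize}
\item[(a)] $J$ is free.
\item[(b)] There are an $(r-24\sigma)$-local submodule $A\subset J$ and a union $S_J$ of at most $2n$ orbits, containing the $c_v$, with the following property. If $Y$ is quasiconvex, then each element of $J(N_r(Y))$ is congruent modulo $A$ to a linear combination of those $\xi_v$ for which all descents from $c_v$ to $Y$ lie in $N_{200\sigma}(S_J)$.
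\item[(c)] $J$ is $(r+2\sigma)$-local.
\item[(d)] If $J$ is $s$-tight, then $r<s+14\sigma$.
\end{itemize}
\end{proposition}
We argue by induction on $\nu=\nu(J)$.

\subsection{Choice of the submodule $A$}
Let $P$ be the free module of rank $\nu$ with $\K$-basis $(e_v)$, and map it onto $J$ by $e_v\mapsto\xi_v$. A sparse set containing the $c_v$ grades $P$, by placing $e_v$ in the component of $c_v$. Consider pairs $(S,P_0)$ for which, for some $j<\nu$,
\begin{itemize}
\item $S$ contains the $c_v$ and is a union of at most $(j+1)n^3$ orbits,
\item $P_0\subset P$ is graded and $P/P_0$ is graded free of rank $\nu-j$, and
\item the image of $P_0$ in $J$ is $(r-40\sigma)$-tight.
\end{itemize}
There is such a pair with $P_0=0$. Choose one with $j$ maximal. Let $A$ be the image of $P_0$, let $Q=P/P_0$, and let $\phi:Q\to J/A$ be the induced surjection. We continue to write $e_v$ for the images in $Q$.

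The module $P_0$ is free of rank $j<\nu$, so the inductive hypothesis applies to $A$ unless $A=0$. By (d), $r(A)<r-26\sigma$. By (a) and (c), $A$ is free and $(r-24\sigma)$-local. If $A\neq0$, let $\xi'_w,c'_w,A',S_A$ be the data that the proposition provides for $A$.

Let $S_J$ consist of all the $c_v$ and $c'_w$. Enlarge $S$ by adding $S_J$ and, equivariantly, a geodesic between each pair of points of $S_J$ at distance at most $500\sigma$. There are at most $4n^2$ orbits of such pairs, so we have added at most $n^3$ orbits. From now on gradings refer to the enlarged set. By construction:
\begin{itemize}
\item[($*$)] If $Z\subset N_{200\sigma}(S_J)$ is connected, then all points of $S_J$ within $200\sigma$ of $Z$ lie in one component of $S$.
\end{itemize}

We are now in the setting of Proposition \ref{dichotomy}. Its second alternative would give $\nu-j$ elements of radius less than $r$ that generate $J$ modulo $A$. Together with generators of $A$, they would contradict the definition of $r(J)$. Hence:
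\begin{itemize}
\item[($**$)] Some nonzero functional on $Q$ kills all $(r-14\sigma)$-small elements.
\end{itemize}

\begin{lemma}\label{nosmall}
Every $(r-40\sigma)$-small element of $Q$ is zero.
\end{lemma}
\begin{proof}
Let $q\ne0$ be such an element. Use Lemma \ref{split} to write $Q/\K[G]q=B\oplus Q'$. The rank of $Q'$ is less than that of $Q$, and it is positive by ($**$). Let $P_1$ be the kernel of $P\to Q'$ and let $A_1\subset J$ be its image.

Consider a functional on $A_1$ that kills all elements of radius at most $r-40\sigma$. It kills $A$, by tightness, and it kills the small lift of $q$. So its pullback to $P_1$ factors through $B$ and is zero. Thus $A_1$ is $(r-40\sigma)$-tight, and $(S,P_1)$ contradicts the maximality of $j$.
\end{proof}

\subsection{Shortest expressions}
\begin{lemma}\label{shortest}
Let $Y$ be quasiconvex and suppose that $q\in Q$ has a lift $f\in F(N_r(Y))$. Write $q=\sum_{v\in\Omega}\lambda_ve_v$ with as few terms as possible. Then, for $v\in\Omega$, all descents from $c_v$ to $Y$ lie in $N_{200\sigma}(S_J)$.
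\end{lemma}
\begin{proof}
If not, one of these descents contains a point $z$ with $d(z,Y)\ge100\sigma$ and $d(z,S_J)>100\sigma$. Choose such a point with $h=d(z,Y)$ maximal, say on a descent from $c_u$. Put $Y_0=N_h(Y)$. By maximality, the $c_v$ have descents $\gamma_v$ to $Y_0$ lying in $N_{100\sigma+1}(S_J)$, and we may take $\gamma_u$ to end at $z$. Let
$$a=\sum_{v\in\Omega}\lambda_v\xi_v-f\in A.$$

We claim that there are an $(r-42\sigma)$-local submodule $A''\subset A$ and a congruence $a\equiv\sum_w\mu_w\xi'_w$ modulo $A''$, in which each $c'_w$ that occurs has a descent to $Y_0$ lying in $N_{500\sigma}(S_J\cup S_A)$. If $A=0$ or $r(A)\le r-44\sigma$, we take $A''=A$ and the empty sum, using (c) for $A$.

Otherwise $26\sigma<r-r(A)<44\sigma$. The set $Y_1=Y_0\cup\bigcup\gamma_v$ is $O(1)$-quasiconvex, so $Y_2=N_{r-r(A)}(Y_1)$ is quasiconvex. Also $a$ is supported in $N_r(Y_1)=N_{r(A)}(Y_2)$. Apply (b) for $A$ to $Y_2$, and take $A''=A'$, which is $(r-50\sigma)$-local. From each $c'_w$ that occurs we can descend to $Y_2$ within $N_{200\sigma}(S_A)$, then reach $Y_1$ in at most $44\sigma$ steps, and then follow some $\gamma_v$ to $Y_0$ if necessary. A descent from $c'_w$ to $Y_0$ stays within $O(1)$ of this path. This proves the claim.

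Apply Lemma \ref{cone} to $A''$, $Y_0$ and the family consisting of the $\lambda_v\xi_v$ and the $-\mu_w\xi'_w$, with $\rho=r-42\sigma$ and $t=r-41\sigma$. Its hypotheses hold because $f\in F(N_t(Y_0))$ and because all centers lie in $S_J$, hence more than $100\sigma$ from $z$. Discard the terms $\mu_w\xi'_w$, which lie in $A$. We obtain $L\subset\Omega$ containing $u$ such that $q_L=\sum_L\lambda_ve_v$ has a lift in $F(B(z,r-40\sigma))$, and such that $\gamma_v$ ends in $B(z,\sigma)$ for $v\in L$.

By ($*$), applied to $B(z,\sigma)\cup\bigcup_L\gamma_v$, the element $q_L$ is $(r-40\sigma)$-small. So $q_L=0$ by Lemma \ref{nosmall}, and the expression for $q$ was not shortest.
\end{proof}

\subsection{End of the induction}
Part (b) follows at once from Lemma \ref{shortest}.

For (a), let $q\in\ker\phi$. Far out on one of the attached rays there is a point $y\notin N_{200\sigma}(S_J)$. Apply Lemma \ref{shortest} with $Y=\{y\}$ and $f=0$. Every descent contains $y$, so $\Omega$ is empty and $q=0$. Hence $J/A\cong Q$ is free, and so is $J\cong A\oplus Q$.

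For (c), let $Y$ be $\sigma$-quasiconvex, $t\ge r+2\sigma$ and $f\in J(N_t(Y))$. The set $Y_0=N_{t-r-\sigma}(Y)$ is quasiconvex and $N_t(Y)=N_{r+\sigma}(Y_0)$. Applying (b) to $N_\sigma(Y_0)$, we get $f\equiv\sum_\Omega\lambda_v\xi_v$ modulo $A$, where the descents from the $c_v$ to $Y_0$ lie in $N_{201\sigma}(S_J)$. Use Lemma \ref{cone} for $Y_0$, with $r+\sigma$ in place of $t$, so that the condition on $d(z,c_v)$ is vacuous. It shows that a nonempty part of this sum is congruent to an element of $J(N_t(Y))$ of radius at most $r+2\sigma$. Subtract this element from $f$ and repeat. When $\Omega$ is exhausted, what remains lies in $A(N_t(Y))$, and $A$ is $(r-24\sigma)$-local. So $J$ is $(r+2\sigma)$-local.

For (d), let $f\in J$ be supported in a ball $B(z,r-14\sigma)$. By Lemma \ref{shortest} with $Y=\{z\}$ and by ($*$), its class in $J/A\cong Q$ is zero or $(r-14\sigma)$-small. So ($**$) gives a nonzero functional on $J$ that kills all such $f$. Thus $J$ is not $s$-tight for any $s\le r-14\sigma$.

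This completes the proof of Proposition \ref{induction} and of Theorem \ref{main}. \qed

\section{Proof of Theorem \ref{families}}\label{continuous}
We use the chain truncation of \cite{AD1,AD2}, but assemble the truncations by \v Cech cohomology instead of over a triangulation. Replacing $Z$ by $p(X)$, we may assume that $Z$ is compact.

For a chain complex $C$, let $\tau C$ be the quotient complex
$$0\to C_k/\ker\partial\to C_{k-1}\to\dots\to C_0\to0.$$
This construction is functorial and preserves chain homotopies. For an open set $U\subset Z$, let $C(U)$ be the singular chain complex, over $\K$, of the $G$-cover of $p^{-1}(U)$ induced by $\phi$. Fix an injective resolution $I$ of $V$, and define presheaves on $Z$ by
$$\mathcal P^b(U)=H^b\Hom_G(\tau C(U),I).$$

\begin{lemma}\label{stalks}
For $b>k$, all stalks of $\mathcal P^b$ vanish.
\end{lemma}
\begin{proof}
Let $U$ be a neighborhood of $z$. Both $X$ and $p^{-1}(z)$ are compact absolute neighborhood retracts. So some neighborhood of the fiber can be homotoped into the fiber within $p^{-1}(U)$. Since $p$ is closed, there is then a neighborhood $U'\subset U$ of $z$ such that $p^{-1}(U')\hookrightarrow p^{-1}(U)$ factors, up to homotopy, through a cell complex $K$ with at most $n$ $k$-cells.

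Hence $\tau C(U')\to\tau C(U)$ factors, up to chain homotopy, through $\tau C(K)$, where $C(K)$ is the cellular chain complex of the induced $G$-cover. The top term of $\tau C(K)$ is $\partial C_k(K)$. This is an $n$-generated submodule of a free module, so it is free. Thus $\tau C(K)$ consists of free modules in degrees at most $k$, and $H^b\Hom_G(\tau C(K),I)=0$. So $\mathcal P^b(U)\to\mathcal P^b(U')$ is zero.
\end{proof}

As $k>0$, the augmentation factors as $C(U)\to\tau C(U)\to\K$. This gives maps
$$\Hom_G(\K,I)\to\Hom_G(\tau C(U),I)\to\Hom_G(C(U),I),$$
natural in $U$. Form the total \v Cech complexes of the last two presheaves of complexes and pass to the limit over open covers of $Z$. (The covers may be indexed by the points of $Z$, as in \cite[II.5.8]{God}, to get a direct system of complexes.) By the theorem on small singular simplices, the last presheaf gives $H^*(X;V)$ for every cover. So $\phi^*$ factors as
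$$H^j(G;V)\to\check{\mathbb H}^j\to H^j(X;V),$$
where $\check{\mathbb H}^*$ is the \v Cech hypercohomology of the middle presheaf.

There is a first quadrant spectral sequence $\check H^a(Z;\mathcal P^b)\Rightarrow\check{\mathbb H}^{a+b}$. Its terms vanish for $a>m$, because covers of multiplicity at most $m+1$ are cofinal. They vanish for $b>k$ by Lemma \ref{stalks}, because a presheaf with zero stalks on a paracompact space has no \v Cech cohomology \cite[II.5.10]{God}. So $\check{\mathbb H}^j=0$ for $j>k+m$. \qed

\section{Examples}\label{examples}
\subsection{Congruence covers}
Let $M^d$ be a closed arithmetic hyperbolic manifold and let $M_i$ be principal congruence covers, of degrees $D_i\to\infty$. There is $\varepsilon>0$ such that $\inj(M_i)\ge\varepsilon\log D_i$ for large $i$; see \cite[3.C.6]{Gr96}, and \cite{Mur} for explicit constants. By Corollary \ref{waist}, every continuous map $M_i\to\mathbb R^m$ has, for each $0<k<d-m$, a fiber that needs at least $\frac12D_i^{c\varepsilon}$ cells of dimension $k$. So along these covers the cellular waist grows at least like a power of the volume.

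\subsection{The rates are optimal}
Fix a PL map $M\to\mathbb R^m$. Its fibers have cell structures with a bounded number of cells. So the fibers of the composition $M_i\to M\to\mathbb R^m$ have cell structures with at most a constant times $D_i\le e^{\inj(M_i)/\varepsilon}$ cells. Thus no bound in Corollary \ref{waist} can grow faster than exponentially.

Similarly, $\pi_1M_i$ is not free, has displacement at least $2\varepsilon\log D_i$, and is generated by at most a constant times $D_i$ elements. So $\log(n+1)$ in Theorem \ref{main} and Corollary \ref{groups} cannot be replaced by any function that is $o(\log n)$. We have not determined the best constants $C$ and $c$.

\subsection{The range of $k$}
A fibered hyperbolic $3$-manifold has finite covers of arbitrarily large injectivity radius, each of which fibers over the circle with connected fiber. Composing with a projection of the circle to an interval gives maps to $\mathbb R$ whose fibers consist of at most two surfaces. These fibers need at most two $0$-cells and two $2$-cells. So Corollary \ref{waist} fails for $k=0$ and for $k=d-m$.

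\begin{remark}
The analogue of the freedom theorem for higher rank symmetric spaces, proposed in \cite[Conjecture 4]{AD2}, is false for every choice of threshold. Fujiwara \cite{Fuj} found cocompact lattices acting on $\mathbb H^2\times\mathbb H^2$ with at most fifteen generators and arbitrarily large displacement.
\end{remark}

\end{document}
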